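\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tcolorbox,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\vc}{\mathrm{vc}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Which Spaces Embed into Graphs of Polylogarithmic Treewidth?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chang, Cohen-Addad, Conroy, Le, Pilipczuk, and Pilipczuk~\cite{CCC25} embedded planar graphs of polynomial aspect ratio into random graphs of treewidth $O(\eps^{-1}\log^3 n)$ with expected distortion $1+\eps$. Le~\cite{Le26} has since reached the optimal treewidth $O(\eps^{-1}\log n)$. We determine how far such embeddings extend. The $n$-point subsets of a class of geodesic spaces embed with expected distortion $1+\eps$ into treewidth $(\eps^{-1}\log n)^{O(1)}$ \emph{if and only if} the class has no large shallow fat cliques. This already follows from embeddings of treewidth $n^{1-\gamma}$ and distortion $1+n^{-\gamma}$. On every other class, facility location has no approximation scheme of complexity $2^{(\eps^{-1}\log n)^{O(1)}}$, unless satisfiability has subexponential circuits for infinitely many input lengths.

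The characterization rests on an approximate min-max theorem that holds in every graph. It relates the treewidth of the best embedding to the congestion of the best flow along polygonal paths with few corners, and it identifies the exponent of $\eps^{-1}\log n$ exactly. One consequence is that graphs excluding a fat minor, including string graphs, embed into treewidth $(\eps^{-1}\log n)^{1+o(1)}$ with distortion $1+\eps$ and a nearly logarithmic additive error.
\end{abstract}

\section{Introduction}

Many metric optimization problems are easy on graphs of small treewidth, so it pays to approximate a metric by such graphs. A \emph{stochastic embedding} of a finite metric $(V,d)$ is a random edge-weighted graph $H$, the \emph{host}, with $V\subseteq V(H)$ and $d_H\ge d$ on $V$. It has \emph{expected distortion} $1+\eps$ if $\E\, d_H(u,v)\le(1+\eps)d(u,v)$ for all $u,v\in V$, and it has \emph{treewidth} $w$ if every host has treewidth at most $w$.

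Every metric embeds into trees with expected distortion $O(\log n)$~\cite{Bar96,FRT04}. Approximation schemes need distortion $1+\eps$, and this has been achieved with polylogarithmic treewidth for one class at a time. After Arora's work on Euclidean space~\cite{Aro98} came doubling metrics~\cite{Tal04} and minor-free graphs~\cite{CLPP23}, in both cases for polynomial aspect ratio. For planar graphs, Chang et al.~\cite{CCC25} lowered the treewidth to $O(\eps^{-1}\log^3 n)$ and conjectured $O(\eps^{-1}\log n)$. Le~\cite{Le26} proved the conjecture, for all minor-free graphs. Each of these proofs uses structure particular to its class, and none tells us where the technique stops.

\begin{question}\label{q}
Which classes of spaces embed with expected distortion $1+\eps$ into treewidth $(\eps^{-1}\log n)^{O(1)}$? Can a class without such embeddings still have the approximation schemes that they provide?
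\end{question}

We answer both parts for geodesic spaces. Throughout, a \emph{space} is a compact geodesic metric space. The main example is a finite connected edge-weighted graph whose edges are viewed as segments. Let $\tw_X(n,\eps)$ be the least $w$ such that every set of at most $n$ points of $X$ has a stochastic embedding of treewidth $w$ and expected distortion $1+\eps$. For a class $\cX$, this and all later parameters denote the supremum over $X\in\cX$.

A \emph{chain} is a sequence of points $(x_0,\dots,x_k)$ with $k\ge1$, repetitions allowed. Its \emph{ends} are $x_0,x_k$ and its \emph{links} are the pairs $(x_{i-1},x_i)$. The \emph{halo} of a link $(a,b)$ is the set of points within distance $3d(a,b)$ of $a$ or $b$. The halo of a chain is the union of the halos of its links. A \emph{fat clique} of \emph{order} $h$ and \emph{depth} $\Lambda$ consists of points $u_1,\dots,u_h$ and, for all $i<j$, a chain from $u_i$ to $u_j$ with at most $\Lambda$ links, such that chains indexed by disjoint pairs have disjoint halos. The links may have very different lengths.

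\begin{theorem}\label{thm:main}
For every class $\cX$ of spaces, the following are equivalent.
\begin{itemize}
\item[(a)] For some $a$, $\tw_\cX(n,\eps)=O((\eps^{-1}\log n)^a)$.
\item[(b)] For some $\gamma\in(0,1)$ and all large $n$, $\tw_\cX(n,n^{-\gamma})\le n^{1-\gamma}$.
\item[(c)] For some $b$, fat cliques of depth $\Lambda$ in the spaces of $\cX$ have order $O(\Lambda^b)$.
\end{itemize}
\end{theorem}

We call such a class \emph{embeddable}. The theorem is a metric counterpart of the equivalence between strongly sublinear separators and polynomial expansion~\cite{PRS94,DN16}. Fat minors come from~\cite{GP23}, and shallow fat minors are studied in~\cite{FLMPP26}. Our obstruction differs in measuring fatness at the scale of each link.

For the second part of Question~\ref{q} we use facility location. An instance has $n$ clients and facilities, located at points of a space. A client $x$ has a demand $q_x\ge0$. A facility $f$ has an opening cost $o_f\ge0$ and a unit price $p_f\ge0$. If $A$ is the set of active clients, opening a set $F$ costs
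\[
\sum_{f\in F}o_f+\sum_{x\in A}q_x\min_{f\in F}\bigl(p_f+d(x,f)\bigr).
\]
An \emph{$\eps$-solver} for the instance is a Boolean circuit that maps each $A$ to a set $F$ of cost within $1+\eps$ of optimal. Thus a solver may preprocess the metric in any way. Our complexity assumption is:
\begin{quote}
(H) For some $\gamma>0$ and all large $m$, no circuit of size $2^{m^\gamma}$ decides satisfiability of formulas of size $m$.
\end{quote}

\begin{theorem}\label{thm:hard}
Assume {\rm(H)}. Facility location on $\cX$ has $\eps$-solvers of size $2^{O((\eps^{-1}\log n)^a)}$ for some $a$ if and only if $\cX$ is embeddable.
\end{theorem}

A fractional version of fat cliques gives much sharper bounds. A \emph{web} of \emph{order} $t$ and \emph{depth} $\Lambda$ is a finitely supported random chain with at most $\Lambda$ links, whose two ends are independent and identically distributed, and whose halo contains each point with probability at most $1/t$. Let $\tau_X(\Lambda)\ge1$ be the supremum of the orders of webs of depth $\Lambda$ in $X$.

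\begin{theorem}\label{thm:minmax}
There is an absolute constant $C$ such that the following hold in every space $X$.
\begin{itemize}
\item[(i)] If $X$ has a web of order $t\ge1$ and depth $\Lambda$, then $\tw_X(n,\eps)\ge t/C-1$ whenever $\eps\le1/(C\Lambda)$ and $n\ge C\Lambda t\log(2t\Lambda)$.
\item[(ii)] If $\tau_X(2\Lambda)\le t$ and $\Lambda\ge C\eps^{-1}\log n\cdot\log^2(2t\Lambda)$, then $\tw_X(n,\eps)\le Ct\log^3(2t\Lambda)$.
\end{itemize}
\end{theorem}

Neither bound involves the aspect ratio or the size of $X$. The depths in (i) and (ii) differ by about $\log n$. Some dependence on $n$ is needed, since planar graphs have $\tau(\Lambda)=O(\Lambda)$ and require treewidth $\Omega(\log n)$~\cite{CG04}. Define the \emph{exponent} of a class as the infimum of the values $a$ in Theorem~\ref{thm:main}(a).

\begin{corollary}\label{cor}
\leavevmode
\begin{enumerate}
\item The exponent of $\cX$ equals $\inf\{a:\tau_\cX(\Lambda)=O(\Lambda^a)\}$. It is unchanged if each space is replaced by a bi-Lipschitz equivalent space, with a uniform constant.
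\item Let $G$ be a connected unweighted $n$-vertex graph with no $K$-fat $K_r$ minor, where $K\ge1$ and $r\ge4$, and let $\ell=\log(r\eps^{-1}\log n)$. In expected polynomial time one can sample a stochastic embedding of $G$ of treewidth $O(r^8\ell^5\eps^{-1}\log n)$ with
\[
\E\, d_H(u,v)\le(1+\eps)d_G(u,v)+O(K\ell\log n).
\]
\item Edge-weighted $K_r$-minor-free graphs have embeddings of the same treewidth with no additive error.
\end{enumerate}
\end{corollary}

Part~1 says that a nearly isometric property survives changes of the metric by any constant factor. Part~2 covers all classes that exclude an induced minor. The low-treewidth embeddings we know for these have additive error $2$ and treewidth about $\sqrt n$, or, for string graphs, an additive error proportional to the diameter; see~\cite[\S4.4]{FKLL26}. Part~3 is polynomial in $r$ and does not use the graph minor structure theorem. For fixed $r$ it is weaker than Le's bound by the factor $\ell^5$, and so it does not recover his polynomial-time approximation schemes.

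\paragraph{How earlier embeddings find their cuts.}
The constructions in~\cite{CLPP23,CCC25,Le26} repeatedly split the terminals in a balanced way and reroute the separated pairs through a few vertices, which we call portals. The recursion has depth about $\log n$ or more, so one step may lengthen a distance by only about an $\eps/\log n$ fraction. In~\cite{CLPP23,CCC25} the portals represent clusters from a random hierarchy. Le assigns each vertex the radius at which its ball has a prescribed measure, hits these balls with few vertices, and applies a separator theorem. All three find the cut by using the excluded minor.

\paragraph{Our ideas.}
We obtain the cut from linear programming duality. A web is a flow with bounded congestion on halos and few links per path. If there is no web of large order, the dual solution is a measure $\omega$ of total mass $t$, which can be read as a fractional set of portals. Let $\rho(x)$ be the radius at which the ball around $x$ has mass $1/\Lambda$. This resembles Le's radius, but here the measure comes from the dual program. It lets us cut an edge of length $\lambda$ near $x$ with probability about $\lambda/(\Lambda\rho(x))$, while a portal within distance $O(\rho(x))$ limits the detour. The radius cancels, leaving an expected detour of about $\lambda/\Lambda$.

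Two difficulties remain. First, serving every point takes about $t\Lambda$ portals, and we can afford only about $t$. We group the candidates by the mass around them and open only those that the cut passes near. Second, rounding a fractional cut in a general graph loses a factor $\log n$ per step. We therefore round in two stages. The first is a partition in the style of~\cite{CKR05} around the candidates; it loses only $\log(t\Lambda)$ and fixes the portals. The second combines Seymour's region growing~\cite{Sey95} with truncated exponential radii~\cite{Bar96}. Its loss is proportional to the progress of the recursion, so the losses telescope.

The use of flows to find separators goes back to~\cite{LR99}, and the passage from a flow to a clique model by sampling follows~\cite{BLR10,Mat14}. The closest work in this respect is that of Bonnet, Le, Pilipczuk, and Pilipczuk~\cite{BLPP26}, who use flows to find coarse separators in fat-minor-free graphs.

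\section{Technical Overview}

We state the three main ingredients and derive Theorems~\ref{thm:main} and~\ref{thm:minmax}(ii) and Corollary~\ref{cor} from them. Theorem~\ref{thm:minmax}(i) is proved in Section~\ref{sec:webs} and Theorem~\ref{thm:hard} in Section~\ref{sec:hard}.

The construction works in a finite graph $G$ with short edges. For $\delta\ge0$, the \emph{$\delta$-halo} of a link $(a,b)$ is defined with radius $3d(a,b)+\delta$. We define $\tau^\delta_G$ like $\tau$, using $\delta$-halos in the finite metric space $(V(G),d_G)$. Let $h_X(\Lambda)$ be the supremum of the orders of fat cliques of depth $\Lambda$ in $X$.

\begin{theorem}\label{thm:webs}
Let $X,X'$ be spaces and let $r\ge4$.
\begin{enumerate}
\item $h_X(\Lambda)/3\le\tau_X(\Lambda)\le\Lambda\,(h_X(3\Lambda)+1)^4$.
\item If a graph $G$ has no $\delta$-fat $K_r$ minor, then $\tau_G^\delta(\Lambda)\le r^8\Lambda$. If $X$ is a $K_r$-minor-free graph, then $\tau_X(\Lambda)\le r^8\Lambda$.
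\item If some bijection $X\to X'$ has bi-Lipschitz distortion $K$, then $\tau_X(\Lambda)\le\tau_{X'}(\lceil2K\rceil\Lambda)$.
\end{enumerate}
\end{theorem}

Our cuts are allowed a larger detour when they shrink the instance by a larger factor.

\begin{definition}[Stochastic Balanced Cut]\label{def:cut}
Let $(Y,d)$ be a finite metric and let $W\subseteq Y$ have $N$ points. Consider a random partition $\cQ$ of $Y$ together with a random nonempty set $P\subseteq Y$ of \emph{portals}. If $u,v$ lie in a common part $Q$, put $\Xi(u,v)=0$ and $N(u,v)=\max\{1,|Q\cap W|\}$. Otherwise put
\[
\Xi(u,v)=\min_{p\in P}\bigl(d(u,p)+d(p,v)\bigr)-d(u,v),\qquad N(u,v)=1.
\]
The pair $(\cQ,P)$ is a \emph{$(w,\eta,\kappa)$-cut} for $W$ if it has the following properties.
\begin{itemize}
\item \textnormal{[Few portals.]} Always $|P|\le w$.
\item \textnormal{[Balanced.]} Every part contains at most $0.96N$ points of $W$.
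\item \textnormal{[Small detour.]} For all $u,v\in Y$, $\ \E\,\Xi(u,v)\le\eta\, d(u,v)\,\E\ln\frac{N}{N(u,v)}+\kappa$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:cuts}
Let $G$ be a connected graph with edge lengths in $(0,\delta]$. Let $\Lambda\ge400$, $\tau^\delta_G(2\Lambda)\le t$, and $L=\lceil\log(2t\Lambda)\rceil$. Every $W\subseteq V(G)$ with $100\le|W|\le e^\Lambda$ has an $(O(tL^3),\,O(L/\Lambda),\,O(L\delta))$-cut, which can be sampled in expected polynomial time.
\end{theorem}

\begin{theorem}\label{thm:frame}
Let $V$ be a set of $n$ points in a finite metric $(Y,d)$. Let $w\ge2$ and $\eta\log w\log n\le1$. Suppose that every $W\subseteq Y$ with $100\le|W|\le\max\{n,50w+100\}$ has a $(w,\eta,\kappa)$-cut. Then $V$ has a stochastic embedding of treewidth $O(w)$, with hosts on $O(wn\log n)$ vertices, such that
\[
\E\, d_H(u,v)\le\bigl(1+O(\eta\log w\log n)\bigr)d(u,v)+O(\kappa\log n).
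\]
\end{theorem}

In Theorem~\ref{thm:cuts} we have $\log w=O(L)$. So if $\Lambda$ is as in Theorem~\ref{thm:minmax}(ii), with $C$ large, the two theorems embed any $n$ vertices of $G$ with
\begin{equation}\label{eq:graph}
\text{treewidth }O(tL^3)\qquad\text{and}\qquad \E\, d_H\le(1+\eps/2)\,d_G+O(\delta L\log n).
\end{equation}
If $\tau(\Lambda)\le A\Lambda^a$ for all $\Lambda$, put $\ell=\log(2A\eps^{-1}\log n)$. We may then take $\Lambda=\Theta_a(\ell^2\eps^{-1}\log n)$ and $t=A(2\Lambda)^a$, which gives
\begin{equation}\label{eq:poly}
L=O_a(\ell),\qquad tL^3=O_a\bigl(A\,(\eps^{-1}\log n)^a\,\ell^{2a+3}\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:minmax}(ii)]
Given $V\subseteq X$, apply \eqref{eq:graph} to the graph of Lemma~\ref{lem:net} below. Choose $\delta$ so small that the total additive error is at most $\eps/2$ times the least distance in $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
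By Theorem~\ref{thm:webs}(1), condition (c) holds exactly when $\tau_\cX$ is polynomially bounded. So (c) implies (a) by Theorem~\ref{thm:minmax}(ii) and \eqref{eq:poly}. Condition (a) implies (b) with $\gamma=1/(a+2)$.

Assume (b), and consider a web of depth $\Lambda$ and order $t\ge\Lambda^{2/\gamma}$. Put $n=\lceil t^{1+\gamma}\rceil$. If $t$ exceeds a suitable constant, then $n\ge C\Lambda t\log(2t\Lambda)$ and $n^{-\gamma}\le1/(C\Lambda)$. Theorem~\ref{thm:minmax}(i) then gives $t/C-1\le n^{1-\gamma}\le2t^{1-\gamma^2}$, so $t$ is bounded. Hence $\tau_\cX(\Lambda)=O(\Lambda^{2/\gamma})$, and (c) holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If $\tau_\cX(\Lambda)=O(\Lambda^a)$, the exponent is at most $a$ by \eqref{eq:poly}. Conversely, if (a) holds with $a$, then by Theorem~\ref{thm:minmax}(i) every web satisfies $t=O((\Lambda\log(2t\Lambda))^a)$. So $\tau_\cX(\Lambda)=O(\Lambda^{a'})$ for all $a'>a$. Invariance follows from Theorem~\ref{thm:webs}(3). For parts 2 and 3, Theorem~\ref{thm:webs}(2) lets us use \eqref{eq:poly} with $A=r^8$ and $a=1$. Part~2 is then \eqref{eq:graph} with $\delta=K$, and part~3 is Theorem~\ref{thm:minmax}(ii).
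\end{proof}

\section{Preliminaries}

We assume $n\ge2$ and $\eps\in(0,1)$. Depths are positive integers, $\log$ has base $2$, and $B(x,R)$ is a closed ball in the metric $d$. A link $e=(a,b)$ has length $|e|=d(a,b)$. We fix a geodesic for every link; the \emph{curve} of a chain is the union of these geodesics. A \emph{$\delta$-fat $K_r$ minor} consists of $r$ connected branch sets and a path joining each two of them, such that any two of these objects are at distance at least $\delta$, except for a path and the two sets that it joins.

We use two standard facts. First, if $H$ has treewidth $w$ and $u_1,\dots,u_N\in V(H)$, then there are at most $w+1$ vertices whose removal leaves no component that contains $u_i$ for more than $N/2$ indices $i$. Second, for some constant $\Delta_0$ and all large $N$, there is a simple graph on $N$ vertices with maximum degree at most $\Delta_0$ in which every set $U$ of at most $N/2$ vertices is left by at least $2|U|$ edges. We call it the \emph{expander}.

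\begin{lemma}[\cite{CKR05}]\label{lem:ckr}
Fix $k$ centers in a finite metric, and $c>0$. Order the centers at random and choose $R$ uniformly in $[c/4,c/2]$. Color each point by the first center within distance $R$, or by the color \emph{blank} if there is none. A set of diameter at most $s$ receives more than one color with probability $O(s\log(k+1)/c)$.
\end{lemma}

\begin{proof}
If the set receives two colors, the first center whose ball meets it does not cover it. For the $i$-th closest center, this confines $R$ to an interval of length $s$ and requires the center to precede the $i-1$ closer ones. That has probability at most $4s/(ci)$. Sum over $i$.
\end{proof}

\begin{lemma}\label{lem:net}
For every space $X$, finite $V\subseteq X$, and $\delta>0$, there is a finite connected graph $G$ with $V\subseteq V(G)\subseteq X$ and edge lengths in $(0,\delta]$, such that $d\le d_G\le d+\delta/2$ and $\tau_G^\delta\le\tau_X$.
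\end{lemma}

\begin{proof}
Take a positive integer $m\ge2\,\mathrm{diam}(X)/\delta$ and a finite set $V(G)\supseteq V$ that comes within $\delta/(4m)$ of every point. Join two vertices at distance at most $\delta$ by an edge of that length. Split a geodesic into $m$ equal pieces and move the division points to nearby vertices; this shows $d_G\le d+\delta/2$. If $z\in X$ is in the halo of a link between two vertices, then a vertex nearest to $z$ is in its $\delta$-halo in $G$. So every web of $G$ is a web of $X$ of the same order.
\end{proof}

\section{From Cuts to Embeddings: Proof of Theorem~\ref{thm:frame}}

A recursive call receives disjoint sets $T,S\subseteq Y$ of \emph{terminals} and \emph{boundary points}. It returns a host containing $T\cup S$, with a tree decomposition whose root bag contains $S$. As in~\cite{CCC25}, some steps balance the boundary to keep it small. We start with $\textsc{Embed}(V,\varnothing)$ at level $0$.

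\begin{tcolorbox}
$\textsc{Embed}(T,S)$:
\begin{enumerate}
\item If $|T|<100$, return the single bag $T\cup S$.
\item \emph{At an even level (terminal step),} sample a cut $(\cQ,P)$ for $W=T$. Put $S_Q=S\cup P$ for each $Q\in\cQ$.

\emph{At an odd level (boundary step),} sample a cut $(\cQ,P)$ for $W=S$; if $|S|<100$, use $\cQ=\{Y\}$ and $P=\varnothing$ instead. Put $S_Q=(S\cap Q)\cup P$.
\item For each $Q$ with $T_Q=(T\cap Q)\setminus P$ nonempty, call $\textsc{Embed}(T_Q,S_Q)$.
\item Create the root bag $S\cup P$. Attach disjoint copies of the returned hosts and decompositions, identifying the points of each $S_Q$ with their copies in the root bag.
\end{enumerate}
Any two vertices in a bag are joined by an edge whose length is their distance in $Y$.
\end{tcolorbox}

Each host vertex is a copy of a point of $Y$, and each edge has its true length. Hence $d_H\ge d$.

\subsection{The width}

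A child shares only $S_Q$ with the rest of the host, and $S_Q$ lies in both root bags. So the decomposition is valid. We claim that $|S|\le49w+100$ at even levels. A terminal step raises this to at most $50w+100$, and the next boundary step leaves at most $0.96(50w+100)+w\le49w+100$. Thus all bags have size $O(w)$. The number of terminals drops by a factor $0.96$ every two levels. So there are $O(\log n)$ levels, each with at most $n$ calls, and the host has $O(wn\log n)$ vertices.

\subsection{The expected distortion}

Put $\theta=\eta\ln(50w+100)\ge\eta$. In a boundary step, $\E\,\Xi(u,v)\le\theta d(u,v)+\kappa$ for all $u,v$. Two vertices of the root bag are at their exact distance.

\begin{lemma}
Suppose that a call is certain to stop within $k$ further levels. Then, with $d=d(u,v)$,
\begin{align}
\E\, d_H(u,v)&\le(1+\theta)^k\,(d+k\kappa)&&\text{for }u\in T,\ v\in S,\label{eq:one}\\
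\E\, d_H(u,v)&\le(1+\theta)^k\bigl((1+\theta\ln|T|)\,d+2k\kappa\bigr)&&\text{for }u,v\in T.\label{eq:two}
\end{align}
\end{lemma}

\begin{proof}
We use induction on $k$; both bounds are clear if the call stops in Step~1. Write $\Xi=\Xi(u,v)$. If $u,v$ lie in different parts, let $p$ be the portal attaining $\Xi$.

For \eqref{eq:one}, the distance is exact if $u\in P$. Otherwise $u\in T_Q$ for some $Q$, and induction applies directly if $v\in S_Q$. In the remaining case the step is a boundary step that separates $u$ from $v$. We apply induction to $(u,p)$ and add the edge $pv$. Given the cut, the expected length is at most $(1+\theta)^{k-1}(d+\Xi+(k-1)\kappa)$. Averaging over the cut gives \eqref{eq:one}.

For \eqref{eq:two}, put $N'=N(u,v)$ in a terminal step and $N'=|T|$ in a boundary step. Given the cut, the expected distance is at most
\[
(1+\theta)^{k-1}\bigl((1+\theta\ln N')\,d+\Xi+2(k-1)\kappa\bigr).
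\]
Indeed, if $u$ or $v$ is a portal, the distance is exact or \eqref{eq:one} applies in a child. If both are terminals of one child, that child has at most $N'$ terminals and \eqref{eq:two} applies. Otherwise we apply \eqref{eq:one} to $(u,p)$ and $(v,p)$.

In a terminal step, the detour bound gives $\E[\theta d\ln N'+\Xi]\le\theta d\ln|T|+\kappa$. In a boundary step, $\E\,\Xi\le\theta d+\kappa$. Both yield \eqref{eq:two}.
\end{proof}

At the root, $k=O(\log n)$ and $\theta k=O(\eta\log w\log n)=O(1)$. So \eqref{eq:two} proves Theorem~\ref{thm:frame}.

\section{Cuts from the Absence of Webs: Proof of Theorem~\ref{thm:cuts}}

Write $Y=V(G)$, $d=d_G$, and $N=|W|$. In this section all halos are $\delta$-halos.

\subsection{A metric that spreads $W$}

Given a measure $\omega$ on $Y$, let the \emph{price} of a link be $1/\Lambda$ plus the $\omega$-mass of its halo. For $u\ne v$, let $D_0(u,v)$ be the least total price of a chain from $u$ to $v$. With $D_0(u,u)=0$, this is a metric.

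\begin{lemma}\label{lem:dual}
There is a measure $\omega$ of total mass $t$ for which every set of $D_0$-diameter at most $0.01$ contains fewer than $0.96N$ points of $W$.
\end{lemma}

\begin{proof}
Choose $\omega$ to maximize $\alpha=\E\min\{D_0(u,v),1\}$, where $u,v$ are independent and uniform in $W$. This is a linear program of polynomial size. A set violating the lemma would give $\alpha\le0.01+(1-0.96^2)<0.09$. We assume $\alpha<0.09$ and derive a contradiction.

Consider a player who, for each pair $u\ne v$, either gives up and pays $1$, or picks a chain from $u$ to $v$ without repeated vertices and pays its price. By the minimax theorem, the player has a randomized strategy that pays at most $\alpha$ on average against every $\omega$. Taking $\omega$ concentrated at a vertex $z$, we get
\[
\Pr[\text{give up}]+\frac{\E[\text{number of links}]}{\Lambda}+t\Pr[z\text{ is in the halo}]\le0.09\qquad\text{for all }z\in Y.
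\]
Say that a trial of this strategy on $(u,v)$ \emph{succeeds} if $u\ne v$ and it yields a chain with at most $\Lambda$ links. By Markov's inequality, it fails with probability at most $1/N+0.09\le0.1$. Let $W'$ consist of those $u\in W$ for which the failure probability, over $v$ and the strategy, is at most $1/4$. Then $|W'|\ge0.6N$.

Pick $u,u'$ independently and uniformly from $W'$. Given them, pick a uniform $v\in W$ and independent trials on $(u,v)$ and $(u',v)$, conditioned on both succeeding. This event has probability at least $1/2$. The two chains form a chain from $u$ to $u'$ with at most $2\Lambda$ links. Its halo contains a given $z$ with probability at most $2\cdot2\cdot\frac1{0.6}\cdot\frac{0.09}t=\frac{0.6}t$. This contradicts $\tau_G^\delta(2\Lambda)\le t$.
\end{proof}

Fix this $\omega$ and define
\[
\rho(x)=\min\{R\ge0:\omega(B(x,R))\ge1/\Lambda\}.
\]
The function $\rho$ is $1$-Lipschitz. Call an edge $xy$ \emph{regular} if $\rho(x),\rho(y)\ge16\delta$. Both ends of any other edge have $\rho\le17\delta$.

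Distinct vertices are at $D_0$-distance at least $1/\Lambda$, however close they are in $G$, so we need a finer metric. Let $D$ be the shortest-path metric in which one may either use a link at its price, or \emph{slide} along a regular edge $xy$ at cost $d(x,y)/(\Lambda\min\{\rho(x),\rho(y)\})$. Then $D\le D_0$, and every regular edge satisfies
\begin{equation}\label{eq:cancel}
\rho(x)\,D(x,y)\le2d(x,y)/\Lambda .
\end{equation}

\begin{lemma}\label{lem:spread}
Let $c=10^{-4}$. Every set of $D$-diameter at most $c$ contains fewer than $0.96N$ points of $W$.
\end{lemma}

\begin{proof}
We show that $D_0\le36D+2/\Lambda$. Since $36c+2/400<0.01$, Lemma~\ref{lem:dual} then applies.

Replace each maximal run of slides in a $D$-shortest path as follows. From the current vertex $x$, take a link to the last vertex of the run that is within $\rho(x)/8$ of $x$, measured along the run. The halo of this link lies within $\rho(x)/2+\delta<\rho(x)$ of $x$, so its price is at most $2/\Lambda$. Unless it ends the run, the link replaces slides of total length at least $\rho(x)/8-\delta\ge\rho(x)/16$. On these slides $\rho\le9\rho(x)/8$, so they cost at least $1/(18\Lambda)$. Hence a run of cost $s$ is replaced at price at most $36s+2/\Lambda$. Every run but the last is followed by a link of price at least $1/\Lambda$, which pays for the term $2/\Lambda$.
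\end{proof}

\subsection{Candidate portals}

\begin{lemma}\label{lem:portals}
There are at most $2t\Lambda$ \emph{candidates} $p\in Y$, each with a \emph{zone} $Z_p\subseteq Y$ that contains $p$ and has $D$-diameter at most a number $s_p$, such that $\sum_p s_p=O(tL^2)$. Moreover, every vertex $x$ has a candidate $p(x)$ whose zone contains $x$ and all its neighbors, and
\begin{equation}\label{eq:near}
d(x,p(x))\le22\rho(x)+20L\delta .
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$. Put $\sigma=\rho(x)/L+\delta$ and $R_i=\rho(x)+10i\sigma$. The balls $B(x,R_i)$ have masses between $1/\Lambda$ and $t<2^L/\Lambda$. So some $i\in\{1,\dots,L\}$ satisfies $\omega(B(x,R_{i+1}))\le2\omega(B(x,R_i))$. Write $R(x)=R_i$, $B_x=B(x,R_i)$, and $M(x)=\omega(B_x)$. Then $10\delta\le R(x)\le11\rho(x)+10L\delta$ and $R(x)\le11L\sigma$.

For $y\in B_x$, split a shortest path from $x$ to $y$ into at most $12L$ links of length at most $2\sigma$. Their halos lie within $7\sigma$ of $B_x$, and hence in $B(x,R_{i+1})$. Each has price at most $1/\Lambda+2M(x)\le3M(x)$. Therefore
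\begin{equation}\label{eq:ball}
D(x,y)\le36L\,M(x)\qquad\text{for all }y\in B_x .
\end{equation}

For $0\le j<L$, let class $j$ consist of the vertices with $2^j\le\Lambda M(x)<2^{j+1}$. Scan each class in order of increasing $R(x)$. If $B_x$ meets $B_p$ for an earlier candidate $p$ of the same class, set $p(x)=p$. Otherwise make $x$ a candidate and set $p(x)=x$. In both cases $d(x,p(x))\le2R(x)$, which gives \eqref{eq:near}. The candidates of class $j$ have disjoint balls, so there are at most $t\Lambda/2^j$ of them.

Let $Z_p$ be the union of the balls $B_x$ with $p(x)=p$. If $p$ has class $j$, three applications of \eqref{eq:ball} put every point of $Z_p$ within $D$-distance $108L\,2^{j+1}/\Lambda$ of $p$. So we can take $s_p=432L\,2^j/\Lambda$. Each class contributes at most $432Lt$ to $\sum_p s_p$.
\end{proof}

\subsection{Construction of the cut}

Call a candidate \emph{heavy} if $s_p>c/4$ and \emph{light} otherwise. Put $\Delta=c/(2L)$.

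\begin{tcolorbox}
$\textsc{Cut}(W)$:
\begin{enumerate}
\item \emph{Color the vertices and fix the portals.} Color $(Y,D)$ as in Lemma~\ref{lem:ckr}, with the light candidates as centers. Let $P$ consist of one fixed vertex, all heavy candidates, and all light candidates whose zones receive more than one color. Repeat until $|P|$ is at most twice its expectation. Each color class other than blank becomes a part.
\item \emph{Split the blank vertices.} Call a vertex \emph{free} if it is not yet in a part. While some $z\in W$ is free:
\begin{enumerate}
\item Let $n_i$ be the number of free points of $W$ within $D$-distance $i\Delta$ of $z$, and let $a_i=1+\ln(N/n_i)$. Choose $0\le i<L$ with $a_{i+1}\ge a_i/2$. Put $a=a_i$ and $\lambda=2a/\Delta$.
\item Sample $\xi\in[0,\Delta]$ with density proportional to $e^{-\lambda\xi}$. The free vertices within $D$-distance $i\Delta+\xi$ of $z$ become a part.
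\end{enumerate}
\item The remaining free vertices, if any, form the last part.
\end{enumerate}
\end{tcolorbox}

The index in Step~2(a) exists because $a_L\ge1$ and $a_0\le1+\Lambda<2^L$. The part made in Step~3 avoids $W$, and all other parts have $D$-diameter at most $c$. So the cut is balanced by Lemma~\ref{lem:spread}.

There are $O(tL^2)$ heavy candidates. By Lemma~\ref{lem:ckr}, a single attempt at Step~1 selects $O(L)\sum_p s_p=O(tL^3)$ light candidates in expectation. So the final set has $|P|=O(tL^3)$. Each attempt is accepted with probability at least $1/2$, so the repetition at most doubles the probability of any event. (An algorithm can use the explicit upper bound in place of the expectation.)

\subsection{Bounding the detour}

Fix $u,v\in Y$ and a shortest path $\pi$ between them in $G$. Suppose that $xy$ is an edge of $\pi$ with $p(x)\in P$. Then $\Xi(u,v)\le2d(x,p(x))$, so by \eqref{eq:near},
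\begin{equation}\label{eq:detour}
\Xi(u,v)\le O(L\delta)+44\rho(x)\cdot\mathbf 1[xy\text{ is regular}].
\end{equation}
Whenever $u$ and $v$ are separated, we will find one such edge and \emph{charge} it the last term of \eqref{eq:detour}. If all of $\pi$ has the same color and that color is not blank, then $u,v$ are not separated. Two cases remain.

\medskip\noindent\textbf{Case 1: $\pi$ has more than one color.}
Let $xy$ be an edge of $\pi$ whose ends have different colors. Both ends lie in $Z_{p(x)}$, so $p(x)\in P$, and we charge this edge. A fixed edge has two colors with probability $O(L)D(x,y)$. By \eqref{eq:cancel}, this case contributes $O(L/\Lambda)\,d(u,v)$ to the expected charge.

\medskip\noindent\textbf{Case 2: $\pi$ is blank.}
Condition on such an outcome of Step~1. If $p(x)$ is light, then $D(x,p(x))\le c/4$ and $x$ is not blank. So $p(x)$ is heavy, and belongs to $P$, for every $x$ on $\pi$.

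Consider an iteration of Step~2 that starts with $u$ and $v$ free, and condition on everything before the choice of $\xi$. Let $f(y)=D(z,y)-i\Delta$, and assume by symmetry that $f(u)\le f(v)$. The new part meets $\{u,v\}$ with probability $q=\Pr[\xi\ge f(u)]$. If it separates $u$ from $v$, then $\xi\ge f(u)$, and some edge $xy$ of $\pi$ satisfies $f(x)\le\xi<f(y)$. We charge that edge. At any $s\in[0,\Delta]$ with $s\ge f(u)$, the density of $\xi$ is
\[
\frac{\lambda e^{-\lambda s}}{1-e^{-\lambda\Delta}}=\lambda\Bigl(\Pr[\xi\ge s]+\frac{e^{-2a}}{1-e^{-2a}}\Bigr)\le\lambda\,(q+2e^{-2a}).
\]
Since $f(y)-f(x)\le D(x,y)$ and $\lambda=O(La)$, inequality \eqref{eq:cancel} bounds the expected charge in this iteration by
\[
O(L/\Lambda)\,d(u,v)\,\bigl(aq+ae^{-2a}\bigr).
\]

We sum over the iterations. We have $ae^{-2a}\le e^{-a}\le n_i/N$, and the iteration removes at least $n_i$ points of $W$. So these terms add up to at most $1$. The expected sum of the terms $aq$ is $\E\,a^*$, where $a^*$ is the value of $a$ in the first iteration whose part meets $\{u,v\}$, or $0$ if there is none. That part has at most $n_{i+1}$ points of $W$. Hence $N(u,v)\le n_{i+1}$, whether or not the pair is separated, and
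\[
a^*\le2a_{i+1}\le2+2\ln\frac N{N(u,v)} .
\]

\medskip
Together the two cases give
\[
\E\,\Xi(u,v)\le O(L\delta)+O(L/\Lambda)\,d(u,v)\Bigl(1+\E\ln\frac N{N(u,v)}\Bigr).
\]
By balance, $N(u,v)\le0.96N$, so the logarithm absorbs the term $1$. This proves Theorem~\ref{thm:cuts}.

\section{Webs as Obstructions: Proofs of Theorems~\ref{thm:minmax}(i) and~\ref{thm:webs}}\label{sec:webs}

To \emph{sample a web along a graph $F$}, draw independent points $u_i$, $i\in V(F)$, from the distribution of its ends. Then, independently for each edge $ij$, draw a chain from the web conditioned on having ends $u_i,u_j$. The chains of any matching of $F$ are independent copies of the web.

\subsection{The treewidth lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:minmax}(i)]
Sample the web along the expander on $N=\lceil C_1t\log(2t\Lambda)\rceil$ vertices, where $C_1$ is a large constant. Let $V$ be the set of all points of the sampled chains. Then $|V|=O(\Lambda N)$.

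Split the edges of the expander into $2\Delta_0$ matchings. Let $z$ be the point in a given position on the chain of a given edge, and fix a matching. At most two of its edges meet the given edge. The chains of the others are independent of each other and of $z$, and in expectation at most $N/(2t)$ of their halos contain $z$. By the Chernoff bound, this number exceeds $N/t$ with probability at most $e^{-N/(6t)}$. There are $O(\Lambda N)$ such events. So we can fix a sample in which every $z\in V$ lies in the halos of at most $2\Delta_0(N/t+2)\le6\Delta_0N/t$ chains.

Take a stochastic embedding of $V$ with treewidth $w$ and expected distortion $1+\eps$, where $\eps\le1/(\Delta_0\Lambda)$. Call a chain \emph{good} if $d_H(a,b)\le2d(a,b)$ for each of its links. By Markov's inequality for $d_H-d\ge0$, a link violates this with probability at most $\eps$. There are at most $\Delta_0N/2$ chains, so in some host $H$ all but $N/2$ of them are good. Fix a shortest path in $H$ for each link.

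Choose a set $S$ of at most $w+1$ vertices such that no component of $H-S$ contains $u_i$ for more than $N/2$ indices. Group the indices by component, and put each $i$ with $u_i\in S$ in a group of its own. By expansion, at least $N$ edges join different groups. So at least $N/2$ good chains have a link whose path meets $S$.

For $s\in S$, consider the links of good chains whose paths contain $s$. Each such link $e$ has an end within $H$-distance $|e|$ of $s$. Let $z\in V$ be such an end of the shortest of these links. Since $d\le d_H$, each of the links $e$ has an end within distance $2|e|$ of $z$, and so has $z$ in its halo. Thus $s$ accounts for at most $6\Delta_0N/t$ chains. It follows that $w+1\ge t/(12\Delta_0)$.
\end{proof}

\subsection{Webs and fat cliques}

\begin{proof}[Proof of Theorem~\ref{thm:webs}]
Say that two chains \emph{clash} if a point of one lies in the halo of the other (the $\delta$-halo, when we work with $\tau^\delta_G$). Two independent copies of a web clash with probability at most $2(\Lambda+1)/t\le4\Lambda/t$. The graph $K_h$ has at most $h^4/8$ pairs of disjoint edges. Hence:
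\begin{quote}
$(*)$ If $t>\Lambda h^4$, some sample of the web along $K_h$ has no clash between chains of disjoint edges.
\end{quote}

\noindent\emph{Part 1.}
For the upper bound, take the sample in $(*)$ and split each link into three equal links along its geodesic. The halo of each piece of $e$ lies within $4|e|/3$ of the ends of $e$. Suppose that halos of pieces of $e$ and $e'$ meet, where $|e'|\le|e|$. Then an end of $e'$ is within $8|e|/3$ of an end of $e$, which is a clash. So the new chains form a fat clique of order $h$ and depth $3\Lambda$.

The lower bound is trivial for $h\le3$. In a fat clique of order $h\ge4$, the points $u_i$ are distinct. Choose $i,j$ independently and uniformly. Take the chain from $u_i$ to $u_j$, or $(u_i,u_i)$ if $i=j$. The edges of $K_h$ whose halos contain a given point pairwise intersect, so there are at most $h-1$ of them. The point therefore lies in the random halo with probability at most $(2(h-1)+1)/h^2\le2/h$.

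\medskip\noindent\emph{Part 2.}
Apply $(*)$ with $h=r^2$, naming the vertices $i$ and $(i,j)$ for distinct $i,j\in\{1,\dots,r\}$. If the geodesics of links $e,e'$ with $|e'|\le|e|$ come within distance $\delta$, then an end of $e'$ is within $|e|+\delta$ of an end of $e$, which is a clash. So the curves of disjoint edges are more than $\delta$ apart. Let the $i$-th branch set be the union over $j$ of the curves from $i$ to $(i,j)$. Join the $i$-th and $j$-th sets within the curve from $(i,j)$ to $(j,i)$. This is a $\delta$-fat $K_r$ minor. For $\delta=0$, the same construction gives a $K_r$ minor in a subdivision of $X$, and hence in $X$.

\medskip\noindent\emph{Part 3.}
Split each link $e$ of a web in $X$ into $\lceil2K\rceil$ equal links, and map the chains to $X'$. If the image of $z$ is in the halo of the image of a piece of $e$, then $z$ is within $3K|e|/\lceil2K\rceil\le3|e|/2$ of an end of that piece. So $z$ is in the halo of $e$, and the new web has the same order.
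\end{proof}

\section{Hardness without Embeddings: Proof of Theorem~\ref{thm:hard}}\label{sec:hard}

Suppose first that $\cX$ is embeddable. Use the hosts of Theorem~\ref{thm:frame}, with expected distortion $1+\eps/2$ and treewidth $w$. For a fixed set of active clients, the optimum in a random host is within $1+\eps$ of the true optimum with probability at least $1/2$. So some list of $n+1$ hosts contains such a host for every active set. The solver finds the optimum in each host and outputs the cheapest solution. It uses the standard dynamic program, which records the cheapest open facility of each vertex in a bag and has size $(nw)^{O(w)}$. This program only compares subset sums of polynomially many fixed reals. These can be replaced by integers with polynomially many bits without changing any comparison~\cite{FT87}.

For the converse, we turn a fat clique into instances of vertex cover. For a facility $f$, write $\varphi_f(x)=p_f+d(x,f)$. A graph on a set of facilities is \emph{realized with margin $\beta$} if each edge $ff'$ has a client $x$ such that $\varphi_f(x)=\varphi_{f'}(x)=v_x>0$, and $\varphi_g(x)\ge(1+\beta)v_x$ for every other facility $g$.

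\subsection{Realizing a subdivision}

\begin{lemma}\label{lem:realize}
Suppose that $X$ has a fat clique of order $h$ and depth $\Lambda$. Let $F_0$ be a connected graph of maximum degree at most $3$ with $2\le|V(F_0)|\le h/30$. Then some subdivision of $F_0$, in which every edge becomes a path of odd length $O(\Lambda)$, is realized in $X$ with margin $\Omega(\Lambda^{-8})$.
\end{lemma}

\begin{proof}
Replace each edge of $F_0$ by a path with $20$ edges. The resulting graph $F$ has at most $h$ vertices, so the fat clique gives each edge $e$ of $F$ a chain, with curve $\pi_e$. Discard links of length zero. Distances between edges of $F$ are measured in its line graph.

\medskip\noindent\emph{Sites.}
Let $r(x)$ be the maximum, over all links $k$ of these chains, of $|k|$ minus the distance from $x$ to the geodesic of $k$. This function is $1$-Lipschitz, and $r\ge|k|$ on the geodesic of $k$. For $x\in\pi_e$, the ball $B(x,r(x))$ lies in the halo of the maximizing link. Since disjoint edges have disjoint halos,
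\begin{equation}\label{eq:local}
B(x,r(x))\text{ meets only curves of edges within distance $2$ of }e.
\end{equation}
Mark $101$ equally spaced points on the geodesic of each link. Let the \emph{sites} be a maximal set of marked points such that $d(f,f')>\min\{r(f),r(f')\}/100$ for all distinct sites. Every point $x$ of a curve has a site within $r(x)/60$. By \eqref{eq:local}, it has $O(\Lambda)$ sites within $r(x)$.

Give each site $f$ an independent uniform price $p_f\in[0,r(f)/400]$, and let $\Phi=\min_f\varphi_f$. On the curves, $\Phi\le r/40$. For distinct sites, $r(f)\le101d(f,f')$, so $p_f<d(f,f')/2$. By the triangle inequality,
\begin{equation}\label{eq:far}
\varphi_f(x)=\varphi_{f'}(x)\quad\Longrightarrow\quad d(x,f)\ge d(f,f')/4\ \text{ and }\ d(x,f)\ge\varphi_f(x)/3 .
\end{equation}

\noindent\emph{Avoiding triple ties.}
Let $\mu=c_1/\Lambda^4$ for a small constant $c_1>0$. Call a point $x$ of a curve \emph{crowded} if three sites satisfy $\varphi_f(x)\le(1+\mu)\Phi(x)$. Place test points at spacing $\mu|k|$ on the geodesic of each link $k$. If $x\in\pi_e$ is crowded, then at a test point $y\in\pi_e$ next to $x$, three sites of $B(y,r(y)/2)$ have values within $3\mu r(y)$ of each other. The price of each site in this ball is uniform on an interval of length at least $r(y)/800$. So for a fixed test point and triple, this has probability $O(\mu^2)$.

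The curve $\pi_e$ has $O(\Lambda/\mu)$ test points, each with $O(\Lambda^3)$ triples. The probability that one of them is tied in this way is $O(\Lambda^4\mu)=O(c_1)$. By \eqref{eq:local}, edges more than $4$ apart involve disjoint sets of sites. The Lov\'asz Local Lemma thus gives prices for which no point is crowded. Fix these prices.

\medskip\noindent\emph{A subdivision.}
Join two sites if both attain $\Phi$ at some point of a curve. The resulting graph is realized with margin $\mu$. Let $S_e$ be the set of sites that attain $\Phi$ somewhere on $\pi_e$. This set is connected because $\pi_e$ is, and it has $O(\Lambda)$ sites. The sets of adjacent edges intersect. By \eqref{eq:local}, the sets of edges more than $4$ apart are disjoint.

On each $20$-edge path, assign the seven sets nearest to each end to that end, and use the six middle sets to connect the two ends. This gives a minor model of $F_0$ whose branch sets and connecting paths have size $O(\Lambda)$. Since $F_0$ has maximum degree at most $3$, the model contains a subdivision of $F_0$ with paths of length $O(\Lambda)$.

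\medskip\noindent\emph{Fixing the parities.}
On each path of even length we subdivide one edge $ff'$, as follows. Let $M(x)=\max\{\varphi_f(x),\varphi_{f'}(x)\}$, and let $J(x)$ be the minimum of $\varphi_g(x)$ over all other sites $g$. The set $\{x\in X:J(x)\ge(1+\mu)M(x)\}$ is nonempty and compact. Let $z$ minimize $M$ on it, and put $M_0=M(z)$. Then
\begin{equation}\label{eq:slope}
M(x)>M_0-\frac{d(x,z)}{1+\mu}\qquad\text{for all }x\ne z.
\end{equation}
Indeed, otherwise $J(x)\ge J(z)-d(x,z)\ge(1+\mu)M(x)$ and $M(x)<M_0$, contrary to the choice of $z$. If $\varphi_f(z)>\varphi_{f'}(z)$, then $z\ne f$, and a short step toward $f$ violates \eqref{eq:slope}. By symmetry, $\varphi_f(z)=\varphi_{f'}(z)=M_0$.

Put a new facility $g$ at $z$, with price $(1-\mu/4)M_0$. Let $s=\mu M_0/8$. Put the client of $fg$ at the point $x$ at distance $s$ from $z$ on a geodesic to $f$; it exists by \eqref{eq:far}. Then $\varphi_f(x)=\varphi_g(x)=v_x=M_0-s$. By \eqref{eq:slope},
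\[
\varphi_{f'}(x)>M_0-\frac s{1+\mu}\ge\Bigl(1+\frac{\mu^2}{16}\Bigr)v_x .
\]
All other sites have value at least $(1+\mu)M_0-s\ge(1+\mu)v_x$. The client of $gf'$ is placed symmetrically.

It remains to check that $g$ does not disturb a client $y$ that comes from a different original edge. At $y$, at least one of $f,f'$ has value at least $(1+\mu)v_y$. Hence
\[
\varphi_g(y)\ge(1-\mu/4)\bigl(M_0+d(y,z)\bigr)\ge(1-\mu/4)M(y)\ge(1+\mu/2)v_y .
\]
So the final subdivision is realized with margin $\mu^2/16$.
\end{proof}

\subsection{The reduction}

Suppose that $\cX$ is not embeddable. By Theorem~\ref{thm:main}, it has a sequence of fat cliques with $h\to\infty$ and $\Lambda=h^{o(1)}$. For each of them, build a graph $F_0$ with $m=\Theta(\sqrt h)$ \emph{hubs}. Join each hub to the roots of three complete binary trees. All the trees have the same depth and between $3m$ and $6m$ leaves. Join every two trees by an edge between leaves used for no other pair. Then $F_0$ has $O(m^2)$ vertices and maximum degree $3$, and Lemma~\ref{lem:realize} realizes a subdivision of it with margin $\beta=\Theta(\Lambda^{-8})$. Give every facility opening cost $1$, and give each client $x$ demand $1/(\beta v_x)$. This fixes an instance with $n=O(m^2\Lambda)$.

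Let $I$ be any graph with at most $m$ vertices and maximum degree at most $3$. Map its vertices to hubs, and route each edge through one tree at each end, using each tree at most once. Every route has an odd number of edges of $F_0$. So the realized graph contains a subdivision $I'$ of $I$ whose paths have odd length $O(\Lambda\log m)$. The vertex cover numbers satisfy
\[
\vc(I')=\vc(I)+\tfrac12\bigl(|E(I')|-|E(I)|\bigr).
\]

Activate the clients of $E(I')$. A client pays $1/\beta$ if an end of its edge is open, and at least $1/\beta+1$ otherwise. Adding one end of each uncovered edge therefore turns a solution of cost $Z$ into a vertex cover of $I'$ of size at most $Z-|E(I')|/\beta$. In particular, the optimum is $|E(I')|/\beta+\vc(I')$. Since $\vc(I)\ge|E(I)|/3$, this is $O(\Lambda^9\log m)\,\vc(I)$.

For some constant $\gamma_0>0$, it is NP-hard to approximate $\vc(I)$ within $1+\gamma_0$ on graphs of maximum degree $3$~\cite{AK00}. An $\eps$-solver with a suitable $\eps=\Theta(1/(\Lambda^9\log m))$ gives such an approximation for all $I$ with at most $m$ vertices. If solvers had the size stated in Theorem~\ref{thm:hard}, this circuit would have size $2^{(\Lambda\log m)^{O(1)}}=2^{m^{o(1)}}$. It would decide satisfiability of formulas of size $m^{\Omega(1)}$ for infinitely many $m$, contradicting (H). This proves Theorem~\ref{thm:hard}.

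\end{document}
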